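\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm U}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Signs over quadratic extensions of totally real fields]{Galois representations attached to self-dual automorphic forms over quadratic extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
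\maketitle

\section{Introduction}

\subsection{Polarizations and signs}\label{defs}

Fix a prime $p$ and put $k=\overline{\Q}_p$. Let $\Gamma$ be a profinite group, $G$ an open subgroup of index two, $\eta$ the character of $\Gamma$ with kernel $G$, and $\mu:\Gamma\to k^*$ a character. We say that a representation $(\rho,V)$ of $G$ is \emph{$\mu$-polarized} if $\Ind_G^\Gamma V$ carries a nondegenerate symmetric bilinear form, with similitude character $\mu$, for which $V$ is totally isotropic.

Choose $s\in\Gamma\setminus G$ and set $B(x,y)=\langle x,sy\rangle$. A polarization is then the same thing as a nondegenerate bilinear form $B$ on $V$ such that
\begin{equation}\label{pol}
B(\rho(g)x,\rho(s^{-1}gs)y)=\mu(g)B(x,y),\qquad B(\rho(s^2)y,x)=\mu(s)B(x,y).
\end{equation}
The first identity says that $\rho$ is isomorphic to
$$\rho^\bot:\ g\mapsto \mu(g)\,{}^t\rho(s^{-1}gs)^{-1}.$$
This can be read on the character of $\rho$, and it does not distinguish $\mu$ from $\mu\eta$. The second identity does: by Schur's lemma, an irreducible $\rho\simeq\rho^\bot$ is polarized for exactly one of $\mu$ and $\mu\eta$.

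Now let $E$ be a number field, $\sigma$ an automorphism of $E$ with $\sigma^2=1$, and $E_0$ its fixed field. We take $G=G_E$, and
$$\Gamma=G_{E_0}\ \text{ if }\sigma\neq1,\qquad \Gamma=G_E\times\{\pm1\}\ \text{ if }\sigma=1.$$
Let $\chi$ be a character of $G_{E_0}$, viewed as a character of $\Gamma$. We say that $\rho$ has \emph{sign $+1$ with respect to $\chi$} if it is $\chi$-polarized, and \emph{sign $-1$} if it is $\chi\eta$-polarized. For $\sigma=1$, this means that $\rho$ is orthogonal, respectively symplectic, with similitude character $\chi$. A reducible representation may have both signs.

\subsection{The context: the conjectures of Clozel and Buzzard--Gee}

Let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A_E)$. At each complex embedding of $E$, the restriction to $\C^*$ of its Langlands parameter is a sum of characters $z^a\bar z^b$. We call the exponents $a$ the \emph{weights} of $\Pi$ at that embedding. We say that $\Pi$ is \emph{algebraic} if its weights are integers, and \emph{regular} if they are distinct at each embedding.\footnote{This is $L$-algebraicity. It differs from Clozel's notion by a twist by $|\det|^{(n-1)/2}$.}

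Suppose that
$$\Pi^\sigma\simeq\Pi^\vee\otimes(\chi\circ N_{E/E_0})$$
for a Hecke character $\chi$ of $E_0$. Let $\As^+$ and $\As^-$ be the two Asai representations if $\sigma\ne1$, and the symmetric and exterior squares if $\sigma=1$. The product of the two partial $L$-functions $L^S(s,\Pi,\As^\pm\otimes\chi^{-1})$ is a Rankin--Selberg $L$-function with a simple pole at $s=1$. Neither factor vanishes there, so exactly one has a pole. If it is the one attached to $\As^\eps$, we say that $\Pi$ has \emph{sign $\eps$ with respect to $\chi$}. This sign determines the classical group from which $\Pi$ comes.

Clozel \cite{Cl} conjectured that an algebraic $\Pi$ has an associated Galois representation. The conjecture of Buzzard and Gee \cite{BG} for classical groups predicts in addition that this representation has the same sign as $\Pi$.

\subsection{The result}

Call a rational prime $q\neq p$ \emph{good} for $\Pi$ if $E$ and $\Pi$ are unramified above $q$. Say that $\rho$ \emph{matches} $\Pi$ at a place $w$ if both are unramified at $w$ and the eigenvalues of $\rho(\Frob_w)$ are the Satake parameters of $\Pi_w$.

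\begin{theorem}\label{main}
Assume that one of the following holds:
\begin{itemize}
\item[(a)] $E$ is a quadratic extension, of any signature, of a totally real field $F$, and $\sigma\in\Gal(E/F)$;
\item[(b)] $E$ is a CM field, and $\sigma$ is any automorphism with $\sigma^2=1$.
\end{itemize}
Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_E)$, of sign $\eps$ with respect to an algebraic Hecke character $\chi$ of $E_0$. Then, for every prime $p$, there is a continuous semisimple representation $\rho_\Pi:G_E\to\GL_n(\overline\Q_p)$ such that
\begin{itemize}
\item[(i)] $\rho_\Pi$ matches $\Pi$ at every place above a good prime;
\item[(ii)] $\rho_\Pi$ has sign $\eps$ with respect to $\chi$.
\end{itemize}
\end{theorem}

There is no local hypothesis on $\Pi$, and $\rho_\Pi$ is not assumed to be irreducible. When $E$ is CM or totally real, (i) is known and the content of the theorem is (ii). For instance, over an imaginary quadratic field, a form of symplectic type has a symplectic Galois representation. When $E$ has both real and complex places, the existence of $\rho_\Pi$ is itself part of the result.

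Let $\omega$ be the cyclotomic character.

\begin{cor}\label{classical}
Let $E$ be a quadratic extension of a totally real field $F$. Let $H$ be the split group $\Sp_{N-1}$ ($N$ odd) or $\SO_{N+1}$ ($N$ even) over $E$, with $\sigma=1$, or the quasi-split group $\U(N)$ attached to $E/F$, with $\sigma\neq1$. Let $\pi$ be a discrete automorphic representation of $H$ having the infinitesimal character of an algebraic representation.

Then there is $\rho_\pi:G_E\to\GL_N(\overline\Q_p)$, of sign $(-1)^{N-1}$ with respect to $\omega^{1-N}$, which matches at almost all places the standard transfer of $\pi$ twisted by $|\det|^{(1-N)/2}$.
\end{cor}

Thus cohomological forms on $\Sp_{2n}$ have, after a Tate twist, Galois representations with values in $\SO_{2n+1}$, and those on $\SO_{2n+1}$ have Galois representations with values in $\mathrm{GSp}_{2n}$. The group $H$ may have factors $\Sp_{2n}(\C)$, $\SO_{2n+1}(\C)$ or $\GL_N(\R)$ at infinity, so it need not have discrete series.

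The full conjecture of \cite{BG} also describes $\rho_\pi$ at the places above $p$ and at the real places of $E$. We prove nothing about those places here.

\subsection{Historical remarks}

Suppose first that $E$ is CM and $\sigma$ is the complex conjugation. Then (i) is the outcome of the work of many authors, completed in \cite{CH}, and (ii) is the theorem of Bella\"iche and Chenevier \cite{BC}. The case of a totally real field with $\sigma=1$ follows; see also Patrikis \cite{Pa}. From these results Shin \cite{Shin} deduced cases of the Buzzard--Gee conjecture for classical groups over totally real fields, the unitary groups being attached to CM extensions.

Over a CM or totally real field, Harris, Lan, Taylor and Thorne \cite{HLTT} and Scholze \cite{Sch} constructed $\rho_\Pi$ without any self-duality assumption. If $\Pi$ is self-dual then so is $\rho_\Pi$, by Chebotarev's theorem, but the construction does not give its sign. For $n$ odd the sign is forced by the determinant, and for $n\leq4$ one can exploit low rank functorialities such as the exterior square. We know of no earlier general result in higher even dimension.

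For $n=2$, the idea of inducing $\Pi$ to a form of irregular weight on a group with a Shimura variety, and of recovering $\rho_\Pi$ by varying a twist, is due to Harris, Soudry and Taylor \cite{HST,Ta}. They used $\mathrm{GSp}_4$. Their method was extended to CM fields by Mok \cite{Mok1}, and to other quadratic extensions of totally real fields in \cite[\S2.7]{BCGP}. A separation by twists also appears in \cite[\S7]{HLTT}.

In higher rank, the congruences we need for irregular weights are due to Boxer, Goldring--Koskivirta \cite{GK} and Pilloni--Stroh \cite{PS}. Fakhruddin and Pilloni \cite{FP} applied them to conjugate self-dual forms on $\GL_n$, and Berger and Weiss \cite{BW} proved that the resulting Galois representations are odd. Our Proposition~\ref{weak} is their result. We include a proof in order to have it for every $p$, with an explicit Pfaffian criterion in place of their Lafforgue pseudocharacters. The principle that a sign survives $p$-adic specialization goes back to \cite{BC}.

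\subsection{Outline of the proof}

Take $E$ imaginary quadratic and $\sigma=1$. One cannot expect $\Pi$ to be a $p$-adic limit of other classical self-dual forms over $E$, so we enlarge it before deforming it.

Choose a second imaginary quadratic field $K$ and put $M=EK$. After a twist, the base change of $\Pi$ to $M$ is conjugate self-dual for $M/E$. We induce it to $K$. The result is a conjugate self-dual form on $\GL_{2n}$ in which each weight occurs at most twice. A computation with Asai $L$-functions shows that, for a suitable twist depending on $\eps$, it comes from $\U(n,n)$. There it is a limit of regular forms, whose signs are known.

Its Galois representation is therefore polarized. On $G_M$ it splits into two halves, which we separate by twisting with characters of large prime order. The polarization restricts to each half. Finally we descend from $M$ to $E$ by varying $K$.

\subsection{Notation and quoted results}\label{quoted}

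Galois representations are continuous and finite dimensional. We fix an isomorphism $k\simeq\C$, let uniformizers correspond to geometric Frobenius elements, and use the same letter for an algebraic Hecke character and its $p$-adic realization. Thus $|\cdot|$ corresponds to $\omega$. We write $\eta_{K/F}$ for the character of a quadratic extension. We use freely cyclic base change and automorphic induction \cite{AC}.

We need the following results. In (Q4)--(Q6), $K$ is a totally imaginary quadratic extension of a totally real field $F$, $c\in G_F$ is a complex conjugation, and
$$\chi_0=\eta_{K/F}\,|\cdot|^{1-2n}.$$
As a Galois character, $\chi_0$ takes values in $\Z_p^*$ and satisfies $\chi_0(c)=1$.

\begin{itemize}
\item[(Q1)] (Shahidi \cite{Sh1,Sh2}.) For $\Pi$ unitary cuspidal and $\chi$ unitary, the function $L^S(s,\Pi,\As^\pm\otimes\chi^{-1})$ is meromorphic and has no zero at $s=1$. It is unchanged if $\Pi$ is twisted by $|\det|^x$ and $\chi$ by $|\cdot|^{2x}$, and we use (Q1) for such twists too.

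\item[(Q2)] (Mok \cite[Theorems 2.4.10 and 2.5.4]{Mok2}.) If $\sigma\neq1$ and $\Pi$ has sign $+1$ with respect to the trivial character, then its local parameter at each nonsplit place is conjugate-orthogonal. In other words, it satisfies \eqref{pol} with $\mu=1$.

\item[(Q3)] (Arthur \cite{Ar}, Mok \cite{Mok2}.) A discrete automorphic representation of a group $H$ as in Corollary~\ref{classical} has a parameter $\boxplus_i\Pi_i[d_i]$, which gives its infinitesimal character and almost all its Satake parameters. Each $\Pi_i$ is cuspidal, of sign $(-1)^{N-d_i}$ with respect to the trivial character.

\item[(Q4)] (\cite{CH,BC}; see \cite[Theorem 2.1.1]{BLGGT}.) Let $P$ be a regular algebraic cuspidal representation over $K$, with $P^c\simeq P^\vee|\det|^j$ for some $j\in\Z$. There is a semisimple Galois representation matching $P$ above the good primes. It admits a nondegenerate \emph{symmetric} form satisfying the first identity of \eqref{pol}, with $s=c$ and $\mu=\omega^j$.

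\item[(Q5)] (Fakhruddin--Pilloni \cite[\S9]{FP}.) Let $P$ be an algebraic cuspidal representation of $\GL_{2n}(\A_K)$, of sign $+1$ with respect to $\chi_0$, in which no weight occurs more than twice at any embedding. Then $P|\det|^{(2n-1)/2}$ is the base change of a cuspidal representation $\pi$ of the quasi-split group $\U(2n)$ whose archimedean components are discrete series or nondegenerate limits of discrete series. For every $p$, there is a semisimple $r_P:G_K\to\GL_{2n}(k)$ matching $P$ above the good primes.

\item[(Q6)] (Pilloni--Stroh \cite[\S3]{PS}; compare \cite{GK}.) Let $\pi$ be as in (Q5) and $p$ any prime. There is a finite set of places $S$ with the following property. For every $e\geq1$ there are cuspidal representations $\pi_1,\dots,\pi_h$ of $\U(2n)$, unramified outside $S$ and discrete series at infinity, such that any element of the spherical Hecke $\Z_p$-algebra outside $S$ which kills all the $\pi_j$ acts on $\pi$ by a scalar in $p^e\overline\Z_p$.\footnote{The statement in \cite{PS} concerns the coherent cohomology of Shimura varieties of Hodge type, hence here the unitary similitude group. As usual, one extends $\pi$ to that group and restricts the approximating forms to $\U(2n)$, enlarging $S$ if necessary. We use only the Hecke operators at split places.}
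\end{itemize}

Through (Q2), (Q3) and (Q5), our results rest on the endoscopic classification for quasi-split classical groups. The inputs left open in \cite{Ar,Mok2} are supplied by the preprints \cite{AGIKMS} and \cite{HD}.

\section{Generalities on polarizations}

\subsection{Four elementary lemmas}

We keep the notation $\Gamma,G,s,\mu$ of \S\ref{defs}. The Asai representation $\As(\rho)$ is the $\Gamma$-stable subspace $V\cdot sV\simeq V\otimes V$ of $\mathrm{Sym}^2(\Ind_G^\Gamma V)$. The identities \eqref{pol} say exactly that $B\in\Hom_\Gamma(\As(\rho),\mu)$. A direct sum of $\mu$-polarized representations is clearly $\mu$-polarized.

\begin{lemma}\label{hyp}
For any $\rho$, the representation $\rho\oplus\rho^\bot$ is $\mu$-polarized.
\end{lemma}

\begin{proof}
Let $W=\Ind_G^\Gamma V$. The tautological symmetric form on $W\oplus(W^\vee\otimes\mu)$ has similitude character $\mu$. Let $V^0\subset W^\vee\otimes\mu$ be the annihilator of $V$. Then $V\oplus V^0$ is totally isotropic, isomorphic to $\rho\oplus\rho^\bot$, and complementary to its translate by $s$.
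\end{proof}

\begin{lemma}\label{twist}
If $\rho$ is $\mu$-polarized and $\lambda$ is a character of $G$, then $\rho\lambda$ is $\mu\cdot(\lambda\circ\mathrm{Ver})$-polarized, where $\mathrm{Ver}:\Gamma^{\rm ab}\to G^{\rm ab}$ is the transfer.
\end{lemma}

\begin{proof}
The same form $B$ works, since $\mathrm{Ver}(g)=g\cdot s^{-1}gs$ and $\mathrm{Ver}(s)=s^2$.
\end{proof}

\begin{lemma}\label{sub}
Let $\rho=\rho_1\oplus\rho_2$ be semisimple and $\mu$-polarized. If $\rho_1\simeq\rho_1^\bot$, and if $\rho_1$ and $\rho_2$ have no common irreducible factor, then $\rho_1$ is $\mu$-polarized.
\end{lemma}

\begin{proof}
The map $x\mapsto B(x,\cdot)$ is an isomorphism $\rho_1\oplus\rho_2\to\rho_1^\bot\oplus\rho_2^\bot$, and its component $\rho_2\to\rho_1^\bot$ vanishes. It is thus block triangular, so the restriction of $B$ to $\rho_1$ is nondegenerate.
\end{proof}

\begin{lemma}\label{rest}
Let $\delta\neq\eta$ be a character of $\Gamma$ of order two. Put $\Gamma'=\ker\delta$ and $G'=G\cap\Gamma'$. If $\rho$ is $\mu$-polarized, then $\rho|_{G'}$ is $\mu|_{\Gamma'}$-polarized. For a given $\rho$ and $\mu$, the converse holds for all but finitely many $\delta$.
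\end{lemma}

\begin{proof}
We may take $s\in\Gamma'$. Then $\As(\rho|_{G'})=\As(\rho)|_{\Gamma'}$, and
$$\Hom_{\Gamma'}(\As(\rho),\mu)=\Hom_\Gamma(\As(\rho),\mu)\oplus\Hom_\Gamma(\As(\rho),\mu\delta).$$
The last space is nonzero for only finitely many $\delta$.
\end{proof}

\subsection{A closedness result}

In this paragraph we assume that $\Gamma\setminus G$ contains an element $c$ of order two, that $\mu(c)=1$, and that $\mu$ takes values in $\Q_p^*$. We fix an even integer $d$.

\begin{prop}\label{closed}
There is a set $\mathcal I$ of polynomials, with coefficients in $\Z_p$, in variables $(X_g)_{g\in G}$, such that a semisimple $r:G\to\GL_d(k)$ is $\mu$-polarized if and only if every element of $\mathcal I$ vanishes at $(\tr r(g))_{g\in G}$.
\end{prop}

\begin{proof}
Let $\tau$ be the anti-involution of $k[G]$ defined by $\tau(g)=\mu(g)\,cg^{-1}c$. By \eqref{pol} with $s=c$, a polarization is a nondegenerate symmetric form for which $r(\tau z)$ is the adjoint of $r(z)$. Call $z$ skew if $\tau z=-z$. We claim that $r$ is polarized if and only if
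\begin{itemize}
\item[(1)] $\tr r\circ\tau=\tr r$, and
\item[(2)] $\det(T-r(xy))$ is a square in $k[T]$ for all skew $x,y\in k[G]$.
\end{itemize}
The squares form a Zariski-closed subset, defined over $\Q$, of the space of monic polynomials of degree $d$. Indeed they are the image of the finite map $Q\mapsto Q^2$.

Suppose that $r$ is polarized. Then (1) is clear. In an orthonormal basis, $X=r(x)$ and $Y=r(y)$ are antisymmetric. If $X$ is invertible, then
$$\det(T-XY)=\big(\mathrm{Pf}(X)\,\mathrm{Pf}(TX^{-1}-Y)\big)^2.$$
As $d$ is even, the invertible antisymmetric matrices are Zariski-dense among the antisymmetric ones, and (2) follows.

Conversely, assume (1) and (2). By (1) we have $r\simeq r^\bot$, and $\tau$ induces an anti-involution of the semisimple algebra $r(k[G])$. The irreducible factors $u$ with $u\not\simeq u^\bot$ occur in pairs, which are polarized by Lemma~\ref{hyp}. If $u\simeq u^\bot$, then $\tau$ acts on the simple factor $\mathrm{End}(u)$ as the adjunction for a form which is symmetric or alternating. In the first case $u$ is polarized.

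In the second case, the skew elements of $\mathrm{End}(u)$ form a symplectic Lie algebra. It contains the elementary matrices $E_{12}$ and $E_{21}$ of a hyperbolic plane, whose product is an idempotent of rank one. Extend these two elements by zero on the other simple factors, and lift them to $k[G]$. Replacing each lift $z$ by $(z-\tau z)/2$, we obtain skew lifts $x,y$. The multiplicity of the eigenvalue $1$ in $r(xy)$ is the multiplicity of $u$ in $r$, which is therefore even by (2). Since $u\oplus u$ is polarized by Lemma~\ref{hyp}, the claim is proved.

The space of skew elements is defined over $\Q_p$, so by Zariski density it suffices to test (2) on $x,y\in\Q_p[G]$. For such $x,y$, Newton's formulas express the coefficients of $\det(T-r(xy))$ as polynomials over $\Q_p$ in the $\tr r(g)$. Thus (1) and (2) are polynomial conditions over $\Q_p$, and we clear denominators.
\end{proof}

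\subsection{A separation result}

Let $\ell$ be a prime. We shall use several times the following obvious fact.
\begin{itemize}
\item[$(*)$] Let a cyclic group $\langle\xi\rangle$ of order $\ell$ act freely on a set $\mathcal X$. An element of $\Z[\mathcal X]$ which is killed by $\xi-1$, and whose support has fewer than $\ell$ elements, is zero.
\end{itemize}
If $\xi$ is a character of $G$ of order $\ell$, then twisting by $\xi$ acts freely on the irreducible representations of dimension less than $\ell$, as one sees by taking determinants. We identify a semisimple representation with its class in the Grothendieck group.

\begin{prop}\label{sep}
Let $\xi$ be a character of $G$ of order $\ell$. Let $R^{(j)}$, for $j\in\Z/\ell\Z$, be semisimple representations of dimension less than $\ell$, such that
$$R^{(j+1)}-R^{(j)}=\xi^j(R^{(1)}-R^{(0)})\quad\text{for all }j.$$
Then there are semisimple representations $a,b$ with $R^{(j)}\simeq a\oplus b\xi^j$ for all $j$.
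\end{prop}

\begin{proof}
The irreducible representations of dimension less than $\ell$ span a free $\Z[\langle\xi\rangle]$-module. Summing the relations shows that $R^{(1)}-R^{(0)}$ is killed by $\sum_j\xi^j$. It is therefore equal to $(\xi-1)b$ for some $b$ in this module. Adding an invariant element to $b$, we may assume that its least coefficient on each orbit is $0$. In particular $b$ is a true representation.

Put $a=R^{(0)}-b$, so that $R^{(j)}=a+\xi^jb$ for all $j$. Given an irreducible $u$, choose $j$ such that $u$ does not occur in $\xi^jb$. The coefficient of $u$ in $a$ is then its multiplicity in $R^{(j)}$, which is nonnegative. So $a$ is a true representation too.
\end{proof}

\section{Proof of the main theorem}

\subsection{Forms whose weights occur at most twice}

We first record how to pass from cuspidal representations to Arthur parameters.

Let $H$ and $\pi$ be as in Corollary~\ref{classical}, and let $\boxplus_i\Pi_i[d_i]$ be the parameter given by (Q3). At each embedding, the infinitesimal character of $\pi$ gives $N$ distinct elements of $\Z+\frac{N-1}2$. Hence $\Pi_i'=\Pi_i|\det|^{(d_i-N)/2}$ is regular algebraic. It has a sign with respect to $|\cdot|^{d_i-N}$.

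\begin{lemma}\label{arthur}
Suppose that each $\Pi_i'$ is matched at almost all places by a semisimple representation $\rho_i$. Suppose also that, whenever $d_i$ is odd, $\rho_i\omega^{(1-d_i)/2}$ has sign $(-1)^{N-1}$ with respect to $\omega^{1-N}$. Then
$$\rho_\pi=\bigoplus_i\bigoplus_{j=0}^{d_i-1}\rho_i\,\omega^{-j}$$
satisfies the conclusion of Corollary~\ref{classical}.
\end{lemma}

\begin{proof}
The Frobenius eigenvalues are the required ones. By Chebotarev's theorem, $(\rho_i\omega^{-j})^\bot\simeq\rho_i\omega^{-(d_i-1-j)}$. So the terms pair off, apart from the middle terms for $d_i$ odd, and we apply Lemma~\ref{hyp}.
\end{proof}

\begin{prop}\label{weak}
For every $p$, the representation $r_P$ of {\rm(Q5)} is $\chi_0$-polarized.
\end{prop}

\begin{proof}
Fix $e\geq1$ and take $\pi_1,\dots,\pi_h$ as in (Q6). By (Q4), and because $\chi_0(c)=1$, Lemma~\ref{arthur} applies to each $\pi_j$ with $N=2n$. It gives $\chi_0$-polarized representations $r_j$ of $G_K$.

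Enlarge $S$ so that all the $r_j$, and $r_P$, match the corresponding forms outside $S$. For a place $w\notin S$ of $K$ which is split over $F$, let $T_w$ be the usual minuscule Hecke operator of $\GL_{2n}(K_w)$. It acts on $\pi_j$ by $\tr r_j(\Frob_w)$ and on $\pi$ by $\tr r_P(\Frob_w)$.

Let $\mathbb T\subset\overline\Z_p^{\,h}$ be the $\Z_p$-algebra generated by the eigenvalues of the $T_w$ on $\pi_1,\dots,\pi_h$. It is finite over $\Z_p$. By (Q6), the eigenvalues on $\pi$ define a homomorphism $f:\mathbb T\to\overline\Z_p/p^e$. The places $w$ have density one. By Chebotarev's theorem and continuity, for every $g\in G_K$ the element $T(g)=(\tr r_j(g))_j$ lies in $\mathbb T$, and
$$f(T(g))=\tr r_P(g)\bmod p^e.$$

Each polynomial in the set $\mathcal I$ of Proposition~\ref{closed} vanishes at $(T(g))_g$. It therefore vanishes modulo $p^e$ at $(\tr r_P(g))_g$. Since $e$ is arbitrary, $r_P$ is polarized.
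\end{proof}

\subsection{Proof under a special hypothesis}

\subsubsection{The hypothesis}

In this subsection the base field is called $M$, and we assume:
\begin{itemize}
\item[(H)] $M$ is a biquadratic extension of a totally real field $F$, it contains a totally imaginary quadratic extension $K$ of $F$, and $\sigma\in\Gal(M/F)$ is nontrivial on $K$.
\end{itemize}
Let $t$ be the generator of $\Gal(M/K)$. The other two quadratic subextensions are $L=M^\sigma$ and $L'=M^{\sigma t}$. The field $M$ need not be CM.

\subsubsection{The statement}

Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_M)$, of sign $\eps$ with respect to an algebraic Hecke character $\chi$ of $L$. Call a prime \emph{very good} if it is good for $\Pi$ and all the places of $F$ above it split in $K$.

\begin{theorem}\label{special}
Under {\rm(H)}, there is a semisimple $\rho:G_M\to\GL_n(k)$, of sign $\eps$ with respect to $\chi$, which matches $\Pi$ at almost all places of degree one and at all places above very good primes.
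\end{theorem}

Replacing $\chi$ by $\chi\eta_{M/L}$ if necessary, we assume that $\eps=+1$.

\subsubsection{Choice of a Hecke character}

By Clozel's purity lemma \cite[Lemme 4.9]{Cl}, there is an integer $\kappa$ such that $a+b=\kappa$ for all the characters $z^a\bar z^b$ occurring in $\Pi_\infty$. Comparing central characters gives $|\chi|=|\cdot|^\kappa$.

\begin{lemma}\label{real}
At each real place $v$ of $L$ we have $\chi_v(x)=x^\kappa$ for all $x\in\R^*$.
\end{lemma}

\begin{proof}
The place $v$ becomes complex in $M$, and $\sigma$ is the complex conjugation there. The local parameter of $\Pi$ is a sum of distinct characters $\varphi_i=z^{a_i}\bar z^{\kappa-a_i}$, and the self-duality of $\Pi$ gives $\chi_v(z\bar z)=(z\bar z)^\kappa$.

Extend $\chi^{-1}$ to a Hecke character $\lambda$ of $M$, not necessarily algebraic. Then $\Pi\lambda$ has sign $+1$ with respect to the trivial character, so $\bigoplus_i\varphi_i\lambda_v$ is conjugate-orthogonal by (Q2). Each summand is trivial on norms, hence conjugate self-dual, and the summands are distinct. The argument of Lemma~\ref{sub} shows that each of them is conjugate-orthogonal, that is, trivial on $\R^*$. As $\varphi_i(x)=x^\kappa$ on $\R^*$, the lemma follows.
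\end{proof}

Put $\nu=\chi^{-1}\cdot(\chi_0\circ N_{L/F})$ and $\kappa'=1-2n-\kappa$. Then $\nu$ is an algebraic Hecke character of $L$ with $|\nu|=|\cdot|^{\kappa'}$. By Lemma~\ref{real}, $\nu_v(x)=x^{\kappa'}$ at each real place $v$.

\begin{lemma}\label{psi}
There are an algebraic Hecke character $\psi$ of $M$ and a finite place $w_0$ of $M$ such that
\begin{itemize}
\item[(i)] $\psi|_{\A_L^*}=\nu$;
\item[(ii)] $\Pi\psi$ is ramified at $w_0$ and unramified at $tw_0$.
\end{itemize}
Given a very good prime $q$, we may take $\psi$ unramified above $q$.
\end{lemma}

\begin{proof}
We first find an algebraic $\psi_0$ which agrees with $\nu$ on $L_\infty^*$.

If $L$ has a real place, then $\nu$ is a power of the norm times a character of finite order. So $\nu=N_{L/\Q}^{\kappa'}$ on all of $L_\infty^*$. We take $\psi_0=\psi_K\circ N_{M/K}$, where $\psi_K$ is a Hecke character of the CM field $K$ equal to $z^{\kappa'}$ at each infinite place.

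Otherwise $L$ and $M$ are CM fields, and $\Gal(M/F)=\{1,\sigma,c,\sigma c\}$ with $c$ the complex conjugation. For an embedding $j$ of $M$, let $b_j$ be the exponent of $\nu_\infty$ at $j|_L$, so that $b_j+b_{jc}=2\kappa'$. In each orbit $\{j,j\sigma,jc,j\sigma c\}$ set
$$(a_j,\ a_{j\sigma},\ a_{jc},\ a_{j\sigma c})=(0,\ b_j,\ \kappa',\ \kappa'-b_j).$$
Then $a_j+a_{jc}=\kappa'$ and $a_j+a_{j\sigma}=b_j$ for all $j$. By the first relation, $(a_j)$ is the infinity type of a Hecke character $\psi_0$. By the second, $\psi_0=\nu$ on $L_\infty^*$.

Next we extend $\nu'=\nu\psi_0^{-1}|_{\A_L^*}$, which is trivial on $L_\infty^*$, to a Hecke character of $M$ of finite order. Choose a $\sigma$-stable compact open subgroup $U'$ of the finite ideles of $M$ such that $\nu'$ is trivial on $U'\cap\A_L^*$. Let $\mathcal N$ be the group of units of $M$ of norm $1$ to $L$. By Chevalley's theorem on congruence subgroups of unit groups \cite{Ch}, there is a $\sigma$-stable open subgroup $U\subset U'$ such that
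$$\mathcal N\cap U\subset(\mathcal N\cap U')^2.$$
Let $x=myu\in\A_L^*$, with $m\in M^*$, $y\in M_\infty^*$ and $u\in U$. Then $m/m^\sigma\in\mathcal N\cap U$, so $m/m^\sigma=f^2=f/f^\sigma$ for some $f\in\mathcal N\cap U'$. Thus $m/f\in L^*$, and the idele $x/(m/f)$ of $L$ has finite part $fu\in U'$. Hence $\nu'(x)=1$. So $\nu'$ defines a character of a subgroup of the finite group $\A_M^*/M^*M_\infty^*U$, and it extends. Multiplying an extension by $\psi_0$, we get an algebraic $\psi_1$ satisfying (i).

Finally, choose a place $w_0$, totally split over $F$ and not above $q$, such that $\Pi$ and $\psi_1$ are unramified at its four conjugates. The places of $M$ above $q$ come in pairs $\{w,\sigma w\}$ with $w\neq\sigma w$. The character $\nu$ is unramified above $q$, because $\Pi$ and $M$ are. Choose a Hecke character $\alpha$ of finite order such that
\begin{itemize}
\item $\alpha$ is ramified at $w_0$ and unramified at its three other conjugates;
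\item for each pair $\{w,\sigma w\}$ above $q$, $\alpha$ equals $\psi_1^{-1}$ on the units at $w$ and is unramified at $\sigma w$.
\end{itemize}
Then $\psi=\psi_1\alpha/\alpha^\sigma$ has all the required properties.
\end{proof}

\subsubsection{Induction to $K$}

Fix $\psi$ and $w_0$ as in Lemma~\ref{psi}. Let $\Theta$ be the group of Hecke characters of $M$ of finite order which are trivial on $\A_L^*$ and unramified at $w_0$ and $tw_0$. For $\theta\in\Theta$, let $P_\theta$ be the automorphic induction of $\Pi\psi\theta$ from $M$ to $K$.

\begin{lemma}\label{induct}
The representation $P_\theta$ satisfies the hypotheses of {\rm(Q5)}.
\end{lemma}

\begin{proof}
By Lemma~\ref{psi}(ii), $\Pi\psi\theta$ is not invariant under $t$, so $P_\theta$ is cuspidal. Its weights at an embedding of $K$ are those of $\Pi\psi\theta$ at the two embeddings of $M$ above it. They are integers, and each occurs at most twice.

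For a representation $\varphi$ of a Galois or Weil group of $M$ we have
\begin{equation}\label{asai}
\As_{K/F}(\Ind_M^K\varphi)\simeq\Ind_L^F\As_{M/L}(\varphi)\ \oplus\ \Ind_{L'}^F\As_{M/L'}(\varphi).
\end{equation}
Indeed, $\Ind_M^F\varphi$ has four summands, indexed by $\Gal(M/F)$. The left side of \eqref{asai} is the subspace of its symmetric square spanned by the products of a summand indexed by $\{1,t\}$ with a summand indexed by $\{\sigma,\sigma t\}$. These four products form two orbits, whose stabilizers correspond to $L$ and $L'$. The same identity holds for the representations of the $L$-groups, hence for the partial $L$-functions.

Twisting by $\psi\theta$ multiplies $\As_{M/L}$ by $(\psi\theta)|_{\A_L^*}=\nu$. We obtain
\begin{multline*}
L^S(s,P_\theta,\As^+_{K/F}\otimes\chi_0^{-1})\\
=L^S(s,\Pi,\As^+_{M/L}\otimes\chi^{-1})\cdot
L^S(s,\Pi\psi\theta,\As^+_{M/L'}\otimes(\chi_0\circ N_{L'/F})^{-1}).
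\end{multline*}
The first factor has a pole at $s=1$ by hypothesis. Since $\Pi\psi\theta|\det|^{(2n-1)/2}$ is unitary, (Q1) shows that the second factor does not vanish there. So the left side has a pole. By (Q1) again, so does the Rankin--Selberg $L$-function of $P_\theta\times P_\theta^c\otimes(\chi_0\circ N_{K/F})^{-1}$. Hence $P_\theta^c\simeq P_\theta^\vee\otimes(\chi_0\circ N_{K/F})$, and $P_\theta$ has sign $+1$ with respect to $\chi_0$.
\end{proof}

Let $r_\theta$ be the Galois representation attached to $P_\theta$. It is $\chi_0$-polarized by Proposition~\ref{weak}.

\subsubsection{Separation of the two halves}

Put
$$\xi_\theta=\theta^t/\theta,\qquad R_\theta=r_\theta|_{G_M}\otimes\theta^{-1}.$$
Let $A_w$ be the multiset of Satake parameters of $\Pi\psi$ at $w$. If $w$ lies above a prime which is good for $\Pi\psi$ and $\theta$, then $R_\theta$ is unramified at $w$, and $\Frob_w$ has eigenvalues
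\begin{equation}\label{eig}
A_w\ \sqcup\ \xi_\theta(w)A_{tw}.
\end{equation}
By Chebotarev's theorem, for all $\theta,\theta'\in\Theta$ we have in the Grothendieck group
\begin{align}
R_{\theta\theta'}-R_{\theta'}&=\xi_{\theta'}(R_\theta-R_1),\label{rel1}\\
(\xi_{\theta'}-1)(R_\theta-R_1)&=(\xi_\theta-1)(R_{\theta'}-R_1).\label{rel2}
\end{align}

Fix a prime $\ell>\max(4n,n^2)$, and let $\Theta_\ell$ be the set of $\theta\in\Theta$ with $\theta^\ell=1$ and $\xi_\theta\neq1$.

\begin{lemma}\label{enough}
Let $w$ be a place of $M$, totally split over $F$, above a prime $q$ which is good for $\Pi\psi$. There is $\theta\in\Theta_\ell$, unramified above $q$, with $\xi_\theta(w)\neq1$.
\end{lemma}

\begin{proof}
The place $w_0$ is not above $q$. By the Grunwald--Wang theorem, there is a Hecke character $\alpha$ of order $\ell$ which is unramified and nontrivial at $w$, and trivial at the other places above $q$ and at the conjugates of $w_0$. Then $\theta=\alpha/\alpha^\sigma$ lies in $\Theta$, and $\xi_\theta(w)=\alpha(w)^{-1}\neq1$.
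\end{proof}

Let $\theta\in\Theta_\ell$. By \eqref{rel1}, Proposition~\ref{sep} applies to the $R_{\theta^j}$. It gives semisimple representations $a_\theta,b_\theta$ of $G_M$ such that
\begin{equation}\label{split}
R_{\theta^j}\simeq a_\theta\oplus b_\theta\,\xi_\theta^j\quad\text{for all }j.
\end{equation}

Let $w$ be a place at which \eqref{eig} holds and $\zeta=\xi_\theta(w)\neq1$. Then $a_\theta$ and $b_\theta$ are unramified at $w$. Let $Y$ be the multiset of eigenvalues of $b_\theta(\Frob_w)$. Comparing \eqref{eig} and \eqref{split} for $j=0$ and $j=1$ gives
$$(\zeta-1)(Y-A_{tw})=0\quad\text{in }\Z[k^*],$$
where $\zeta$ acts by translation. The support of $Y-A_{tw}$ has at most $3n$ elements, so $Y=A_{tw}$ by $(*)$. Consequently $a_\theta(\Frob_w)$ has eigenvalues $A_w$. Such places $w$ exist, so $a_\theta$ and $b_\theta$ both have dimension $n$.

These representations do not depend on $\theta$. Indeed, for $\theta,\theta'\in\Theta_\ell$, the relation \eqref{rel2} reads
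$$(\xi_\theta-1)(\xi_{\theta'}-1)(b_\theta-b_{\theta'})=0.$$
The element $(\xi_{\theta'}-1)(b_\theta-b_{\theta'})$ has at most $4n<\ell$ irreducibles in its support. Two applications of $(*)$ give $b_\theta=b_{\theta'}$, and then $a_\theta=R_1-b_\theta=a_{\theta'}$. We call them $a$ and $b$.

By Lemma~\ref{enough}, $a$ matches $\Pi\psi$ and $b$ matches $(\Pi\psi)^t$ at every place which is totally split over $F$ and lies above a prime good for $\Pi\psi$. These places have density one, so $b\simeq a^t$.

Consider now a place $w$ above a prime good for $\Pi\psi$, with $tw=w$. The representation $R_1\simeq a\oplus a^t$ is unramified at $w$, with Frobenius eigenvalues $A_w\sqcup A_w$. Since $t$ lifts to the decomposition group, $a(\Frob_w)$ and $a^t(\Frob_w)$ are conjugate. So $a$ matches $\Pi\psi$ at $w$ as well.

\subsubsection{End of the proof}

Put $\rho=a\psi^{-1}$. It matches $\Pi$ at almost all places of degree one, so it does not depend on the choice of $\psi$. If $q$ is very good, we may choose $\psi$ unramified above $q$. A place above $q$ is either totally split over $F$ or fixed by $t$. By what precedes, $\rho$ matches $\Pi$ at all these places.

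It remains to determine the sign. Take $\theta\in\Theta_\ell$. Each pair formed by an irreducible factor of $a$ and one of $b$ excludes at most one value of $j\in\Z/\ell\Z$, and $\ell>n^2$. So there is a $j$ such that $a$ and $b\xi_\theta^j$ have no common factor.

We apply Lemma~\ref{rest} to $r_{\theta^j}$, with $\Gamma=G_F$, $G=G_K$ and $\Gamma'=G_L$. It shows that
$$r_{\theta^j}|_{G_M}\simeq a\theta^j\oplus b\,\xi_\theta^j\theta^j$$
is $\chi_0|_{G_L}$-polarized. The first summand matches $\Pi\psi\theta^j$ on a set of density one, so it is isomorphic to its own $\bot$ for this character. By Lemma~\ref{sub}, $a\theta^j=\rho\psi\theta^j$ is $\chi_0|_{G_L}$-polarized.

By class field theory, $(\psi\theta^j)\circ\mathrm{Ver}=\nu$. Lemma~\ref{twist} now shows that $\rho$ is polarized for $\chi_0|_{G_L}\,\nu^{-1}=\chi$. This proves Theorem~\ref{special}. \qed

\subsection{Removal of hypothesis (H)}

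We now prove Theorem~\ref{main}.

\subsubsection{Case (a)}

For an imaginary quadratic field $K_0\not\subset E$, put $K=FK_0$ and $M=EK_0$. Extend $\sigma$ to $M$ by the complex conjugation of $K_0$. Then (H) holds. The base change $\Pi_M$ is regular algebraic, and it is cuspidal for all but finitely many $K_0$. We discard the exceptions.

Let $\Gamma$ and $\eta$ be attached to $(E,\sigma)$ as in \S\ref{defs}. Let $\eta_0$ be the quadratic character of $K_0$, viewed as a character of $G_{E_0}$ and of $\Gamma$. With $L=M^\sigma$ as before, we have $G_L\simeq\ker(\eta\eta_0)\subset\Gamma$. For $\sigma\neq1$ this is the inclusion $G_L\subset G_F$. For $\sigma=1$ we have $L=E$, and it is the map $g\mapsto(g,\eta_0(g))$. In both cases $G_L\cap G_E=G_M$, and $\eta$ restricts to $\eta_{M/L}$.

Put $\chi_L=\chi\circ N_{L/E_0}$. Restricting the Asai representation to $\ker(\eta\eta_0)$ gives
$$L^S(s,\Pi_M,\As^\eps\otimes\chi_L^{-1})=L^S(s,\Pi,\As^\eps\otimes\chi^{-1})\cdot L^S(s,\Pi,\As^{-\eps}\otimes(\chi\eta_0)^{-1}).$$
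By (Q1), $\Pi_M$ has sign $\eps$ with respect to $\chi_L$. Theorem~\ref{special} provides a representation $\rho_{K_0}$ of $G_M$ with this sign. It matches $\Pi_M$ at almost all places of degree one, and at all places above the good primes which split in $K_0$.

We use the following patching lemma \cite{So}. Let $\mathcal M$ be a family of quadratic extensions of $E$ such that each finite place of $E$ splits in infinitely many of them. Suppose given, for each $M\in\mathcal M$, an $n$-dimensional semisimple representation of $G_M$ which is $\Gal(M/E)$-invariant, and suppose that any two of these become isomorphic over the compositum. Then they are all restrictions of one semisimple representation of $G_E$.

The $\rho_{K_0}$ satisfy these conditions by Chebotarev's theorem, and we obtain $\rho_\Pi$. Given a good prime $q$, choose $K_0$ in which $q$ splits. Then $\rho_\Pi$ matches $\Pi$ above $q$, which is (i).

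Let $\mu$ be $\chi$ if $\eps=+1$, and $\chi\eta$ if $\eps=-1$. For every $K_0$ in our family, $\rho_\Pi|_{G_M}$ is $\mu|_{G_L}$-polarized. The characters $\delta=\eta\eta_0$ so obtained are infinite in number. By the converse part of Lemma~\ref{rest}, $\rho_\Pi$ is $\mu$-polarized, which is (ii).

\subsubsection{Case (b)}

Let $c$ be the complex conjugation of $E$, which commutes with $\sigma$. If $\sigma\in\{1,c\}$, we are in case (a). Otherwise $E$ satisfies (H), with $F=E^{\langle\sigma,c\rangle}$ and $K=E^{\sigma c}$. By \cite[Theorem A]{HLTT} there is a representation $\rho_\Pi$ satisfying (i). It is isomorphic to the representation of Theorem~\ref{special} by Chebotarev's theorem, so it satisfies (ii). \qed

\subsection{Proof of Corollary~\ref{classical}}

Theorem~\ref{main} attaches a Galois representation $\rho_i$ to each $\Pi_i'$. If $d_i$ is odd, then $\Pi_i|\det|^{(1-N)/2}$ is regular algebraic, and by (Q3) it has sign $(-1)^{N-1}$ with respect to $|\cdot|^{1-N}$. Its Galois representation is $\rho_i\omega^{(1-d_i)/2}$, which has the same sign by Theorem~\ref{main}. We conclude by Lemma~\ref{arthur}. \qed

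\end{document}
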